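\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\SSS}{\mathsf S}
\newcommand{\AAA}{\mathsf A}
\newcommand{\MC}{\mathcal M}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cf}{\mathsf{cf}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\cyc}{\mathsf{cyc}}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{McKay graphs for alternating groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symmetric or alternating group of degree at least $5$, and let $\F$ be an algebraically closed field. We prove that a tensor product of simple $\F G$-modules has the regular module as a direct summand as soon as its dimension is at least $|G|^C$, where $C$ depends neither on $G$ nor on $\F$. This determines the diameter of the McKay graph of every nontrivial simple module for an alternating group, in every characteristic, up to an absolute constant factor. Thus the conjectures of Liebeck--Shalev--Tiep and of Gill, made for complex characters, hold for the modular representations of alternating groups as well.
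\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $\F$ an algebraically closed field, and $V$ an $\F G$-module. The {\it McKay graph} $\MC(G,V)$ has the simple $\F G$-modules as its vertices, and an arrow from $D$ to $D'$ whenever $D'$ is a composition factor of $V\otimes D$.

Over the complex numbers, Liebeck, Shalev and Tiep \cite{LST1} conjectured that the diameter of $\MC(G,V)$ is $O(\log|G|/\log\dim V)$ when $G$ is a non-abelian simple group and $V$ is simple and nontrivial. Sellke \cite{Se} proved the analogue for symmetric groups, and the alternating groups were deduced from this in \cite{LST2}. Larsen and Tiep \cite[Theorem 8.3]{LT} completed the proof by treating the groups of Lie type. A stronger conjecture of Gill, recorded in \cite{LST2}, allows different factors: a product of irreducible characters should contain all irreducible characters once its degree exceeds $|G|^C$.

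Much less is known in positive characteristic. Modular McKay graphs were studied in \cite{BDLT} and \cite{No}. The latter paper shows that the natural module of $\mathrm{SL}_n(p)$ gives diameter $(p-1)(n^2-n)/2$, so the conjectures cannot hold for all simple groups over all fields. For symmetric and alternating groups, Kleshchev, Larsen and Tiep \cite{KLT} proved growth of modular tensor products, but only for modules whose composition factors have dimension less than $2^{n^{2/3}}$. The tools used in \cite{Se,LST2}, such as the hook length formula and the semigroup property of Kronecker coefficients, are not available here; even the dimensions of the simple modules are unknown.

Our main result shows that for these groups the strongest form of the conjecture is nevertheless true, uniformly in the characteristic.

\begin{theorem}\label{main1}
There is an absolute constant $C$ with the following property. Let $G=\SSS_n$ or $\AAA_n$ with $n\ge5$, let $\F$ be an algebraically closed field of any characteristic, and let $V_1,\dots,V_s$ be simple $\F G$-modules such that
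$$\prod_{i=1}^s\dim V_i\ge |G|^C.$$
Then the regular module $\F G$ is a direct summand of $V_1\otimes\cdots\otimes V_s$.
\end{theorem}

Dimension at least $|G|$ is clearly necessary. The conclusion implies that every simple module occurs both as a submodule and as a quotient of the product. It is a quantitative form of the theorem of Bryant and Kov\'acs \cite{BK} on free summands of tensor products. Taking all the $V_i$ equal, we obtain the order of magnitude of all the diameters.

\begin{theorem}\label{main2}
There are absolute constants $c,C>0$ such that, for $G=\AAA_n$ with $n\ge5$, every algebraically closed field $\F$ and every nontrivial simple $\F G$-module $V$,
$$c\,\frac{\log|G|}{\log\dim V}\le \mathrm{diam}\,\MC(G,V)\le C\,\frac{\log|G|}{\log\dim V}.$$
\end{theorem}

Our last result involves only the number of factors.

\begin{theorem}\label{main3}
There is an absolute constant $C$ such that, for $G$ and $\F$ as in Theorem \ref{main1}, every tensor product of at least $Cn$ simple $\F G$-modules of dimension greater than $1$ has $\F G$ as a direct summand.
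\end{theorem}

For $\F=\mathbb C$, Theorems \ref{main1} and \ref{main3} specialize to the alternating case of Gill's conjecture and of \cite[Conjecture 4]{LST2}. The proofs do not use the known complex case of Theorem \ref{main2}.

The argument has three steps. First, a variant of Latyshev's proof \cite{La} of Regev's codimension theorem shows that a large simple module is faithful for the group algebra of a large Young subgroup. Secondly, we show that tensor products enlarge the orbits of such Young subgroups at the optimal rate, until they have size $n^c$. This rests on a bound for tilting multiplicities (Proposition \ref{key}), which gives enough control over certain sums of Brauer characters without computing any of them. Its proof uses two ideas from tensor categories: the splitting objects of \cite{BEO}, and the use of antisymmetrizers to bound lengths in \cite{CEO1}. Related quotients of tilting categories are studied in \cite{CEO2}. Finally, Steinberg modules and block theory take us from orbits of size $n^c$ to the whole group, using boundedly many factors.

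Section \ref{prel} develops the representation theory that we need. Section \ref{young} contains the results on Young subgroups. The theorems are proved for symmetric groups in Section \ref{sym} and for alternating groups in Section \ref{alt}.

\section{Some modular representation theory for symmetric groups}\label{prel}

The multiplicities in characteristic $0$ are the same as in any characteristic greater than $n$, so we assume that $\F$ has characteristic $p>0$. All constants, and all bounds implicit in the words ``$n$ large'', are independent of $p$. Modules are finite-dimensional, and $\Omega=\{1,\dots,n\}$. For a permutation $g$, let $\supp(g)$ be the number of points it moves and $\cyc(g)$ its number of cycles, including fixed points.

\subsection{Reduction lemmas}

Let $U$ be an $\F G$-module and $H\le G$. We say that $U$ {\it involves} a simple $\F H$-module $E$ if $E$ is a composition factor of $U|_H$, and that $U$ {\it covers} $H$ if it involves every such $E$. We say that $U$ is {\it full on} $H$ if the algebra $\F H$ acts faithfully on $U$. As $\F H$ is self-injective, this means that every indecomposable projective module is a summand of $U|_H$. If $H=G$ we just say that $U$ is {\it full}.

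Let $\cf(U)$ be the span of the matrix coefficients of $U$, a space of functions $G\to\F$ which is stable under translations. It contains the matrix coefficients of all subquotients of $U$, and $\cf(U\otimes W)$ is spanned by $\cf(U)\cf(W)$. The module $U$ is full if and only if $\cf(U)$ contains a function with support $\{1\}$. In particular, the tensor product of a full module and a nonzero module is full.

\begin{lem}\label{easy}
\begin{enumerate}[\rm(i)]
\item Let $G=\SSS_n$ or $\AAA_n$ with $n\ge5$. A tensor product of $n!$ modules, each having a composition factor of dimension greater than $1$, is full.
\item For every $N$ there is a $p$-core whose size $N'$ satisfies $N-\sqrt{2N}\le N'\le N$. Hence $\SSS_{N'}$ has a projective simple module.
\item Suppose that $H$ has a projective simple module $S$. For each simple module $E$ there is a simple module $E'$ such that, if $U$ involves $S$ and $U'$ involves $E'$, then the projective cover of $E$ is a summand of $(U\otimes U')|_H$. In particular, if $U$ and $U'$ cover $H$, then $U\otimes U'$ is full on $H$.
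\end{enumerate}
\end{lem}

\begin{proof}
(i) No $g\ne1$ acts as a scalar on such a module, so the module has a coefficient $f$ with $f(1)\ne0=f(g)$. Use one module for each $g$, and multiply.

(ii) The partitions $(u+j(p-1),\dots,u+(p-1),u)$, with $j\ge0$ and $0\le u\le p-1$, are $p$-cores. Increasing $u$ by one increases the size by $j+1$, and the pairs $(j,p-1)$ and $(j+1,0)$ give the same partition. The size is at least $j^2/2$, and the claim follows.

(iii) Let $E'$ be a simple submodule of $S^*\otimes E$. The projective module $S\otimes E'$ maps onto $E$, and is a subquotient, hence a summand, of $(U\otimes U')|_H$.
\end{proof}

For subgroups $Y_1,\dots,Y_s,Z$ of $G$, write
$$(Y_1,\dots,Y_s)\to Z$$
if there are simple $\F Y_i$-modules $E_i$ with the following property: $W_1\otimes\cdots\otimes W_s$ is full on $Z$ whenever each $W_i$ is an $\F G$-module involving $E_i$. A list of $s$ copies of $Y$ is written $Y^{[s]}$. We use the following rules.
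\begin{enumerate}[(R1)]
\item The relation is preserved on conjugating any of the subgroups, on enlarging $G$ or any $Y_i$, and on lengthening the list.
\item If $(Y_{ij})_i\to Z_j$ in $G_j$ for each $j$, then $(\prod_jY_{ij})_i\to\prod_jZ_j$ in $\prod_jG_j$.
\item If $(Y_{ij})_i\to Z_j$ for each $j$, and $(Z_j)_j\to Z$, then $(Y_{ij})_{i,j}\to Z$.
\end{enumerate}
Here (R1) and (R3) are immediate. For (R2), a module $W_i$ involving $\boxtimes_jE_{ij}$ has a composition factor $\boxtimes_jW_{ij}$ in which $W_{ij}$ involves $E_{ij}$. Then $\bigotimes_iW_i$ has the subquotient $\boxtimes_j(\bigotimes_iW_{ij})$.

\begin{lem}\label{laty}
There is an absolute constant $c$ such that every nonzero $\F\SSS_n$-module $U$ is full on some Young subgroup $Y$ for which the image of $\F\SSS_n$ in $\End(U)$ has dimension at most $c^n|Y|^4$.
\end{lem}

\begin{proof}
Let $Y$ be a largest Young subgroup on which $U$ is full. Order $\SSS_n$ lexicographically. Call $g$ {\it standard} if its image in $\End(U)$ is not a linear combination of the images of smaller permutations. The standard permutations give a basis of the image.

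Let $g$ be standard. Partition $\Omega$ into sets $I_1,I_2,\dots$ by repeatedly removing a longest decreasing subsequence of $g$, and let $Y'=\prod_j\Sym(I_j)$. Then $g$ is the largest element of $gY'$. A nonzero element of $\F Y'$ annihilating $U$ could be translated to a relation expressing $g$ in terms of the other elements of $gY'$. So $U$ is full on $Y'$, and $|Y'|\le|Y|$.

By construction, the union of the $I_j$ with $2^u\le|I_j|<2^{u+1}$ contains no decreasing subsequence of length $2^{u+1}$. It is therefore a union of fewer than $2^{u+1}$ increasing subsequences. Label these by distinct integers in $[2^{u+1},2^{u+2})$, for every $u$. The product of the labels of all $n$ positions is at most
$$4^n\prod_j|I_j|^{|I_j|}\le z:=(4e)^n|Y|.$$
Now $g$ is determined by the labels of its positions together with those of its values. At most $z^2\zeta(2)^n$ sequences of $n$ positive integers have product at most $z$. Hence there are at most $z^4\zeta(2)^{2n}$ standard permutations.
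\end{proof}

Let $G=\SSS_n$ or $\AAA_n$. Call an $\F G$-module {\it $(l,j)$-local} if there are disjoint sets $T,J\subset\Omega$ with $|T|=l$ and $|J|\le j$, a vector $v$ fixed by $\Alt(\Omega\smallsetminus(T\cup J))$, and disjoint $3$-cycles $\tau_1,\dots,\tau_l$, each moving one point of $T$ and two points outside $T\cup J$, such that $\prod_a(\tau_a-1)v\ne0$.

\begin{lem}\label{local}
Let $l\ge1$ and $5l+4j\le n$. If $U_1,\dots,U_8$ are $(l,j)$-local and $T\subset\Omega$ has size $l$, then $\cf(\bigotimes_iU_i)$ contains a function which is nonzero at $1$ and vanishes outside the setwise stabilizer of $T$.
\end{lem}

\begin{proof}
Conjugate the data for each $U_i$ in $G$, as follows. All eight modules use the given set $T$. The first four use the same $3$-cycles, and have pairwise disjoint sets $J_i$. The same holds for the last four, and the two families of $3$-cycles have no moved point in common outside $T$. Choose linear forms $\xi_i$ such that the coefficients
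$$f_i(g)=\xi_i\Bigl(\prod_a(\tau_a-1)\,gv_i\Bigr)$$
are nonzero at $1$.

Suppose that $\prod_if_i(g)\ne0$. A $3$-cycle disjoint from $g(T\cup J_i)$ fixes $gv_i$. So each $3$-cycle of the first family meets $g(T\cup J_i)$ for $i=1,\dots,4$. It cannot meet four disjoint sets $gJ_i$, so it meets $gT$. Since $|gT|=l$, every point of $gT$ is moved by the first family. The same is true of the second family, whence $gT=T$.
\end{proof}

Suppose that $U$ is full on $\Alt(\Omega\smallsetminus J)$, where $|J|\le j$ and $5l+4j\le n$. A direct sum of copies of $U$ contains the permutation module of this subgroup on $l$-tuples of distinct points, and so is $(l,j)$-local. It has the same coefficients as $U$. Hence {\it Lemma \ref{local} also applies to modules which are full on $\AAA_{n-j}$}.

\begin{lem}\label{boost}
Let $s$ be fixed. Suppose that for all large $n$ we are given $Y_n\le\SSS_n$ such that $Y_n^{[s]}\to\SSS_N$ for some $N\ge0.98n$. Then $Y_n^{[s']}\to\SSS_n$ for all large $n$, where $s'$ depends only on $s$.
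\end{lem}

\begin{proof}
Let $l=\lfloor n/10\rfloor$. Eleven $l$-sets cover $\Omega$. So to obtain a full module it is enough to produce, for each $l$-set $T$, a coefficient which is nonzero at $1$ and is supported on the pointwise stabilizer of $T$.

(i) We first show that, for all large $n$, some tensor product of boundedly many simple $\F\SSS_n$-modules is full. By hypothesis, some product $U$ of $s$ simple modules is full on $\SSS_N$, and so on all conjugates of $\SSS_N$. Let $\sigma$ be an $l$-cycle on $T$, viewed as a vector in $\End(U)=U\otimes U^*$. It is fixed by $\Sym(\Omega\smallsetminus T)$. Applying $\prod_a(\tau_a-1)$ to it gives a signed sum of $2^l$ distinct permutations of a set of size $3l\le N$, which is nonzero in $\End(U)$. So $U\otimes U^*$ is $(l,0)$-local, and Lemma \ref{local} gives a coefficient supported on the setwise stabilizer of $T$.

For $\sigma'\in\Sym(T)$, choose $f\in\cf(U)$ whose restriction to $\Sym(T)$ has support $\{\sigma'\}$. Then $g\mapsto f(g\sigma'g^{-1})$ lies in $\cf(U\otimes U^*)$. On the stabilizer of $T$ it is nonzero exactly when $g$ centralizes $\sigma'$. Applying this to two generators of $\Sym(T)$ reduces the support to the pointwise stabilizer. Thus $(U\otimes U^*)^{\otimes110}$ is full.

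(ii) By (R3), it remains to show that a product of boundedly many arbitrary modules $U_i$, each full on $\SSS_N$, is full. Eight of them give a coefficient supported on $K=\Sym(T)\times\Sym(\Omega\smallsetminus T)$. By (i) applied to $l$, there are boundedly many simple $\Sym(T)$-modules $E_i$ with full product. For each of these take a further module $U_i$. It involves a $K$-module $E_i\boxtimes E_i'$. The subquotient $(\bigotimes E_i)\boxtimes(\bigotimes E'_i)$ then supplies a coefficient which is nonzero at $1$ and vanishes on $K\smallsetminus\Sym(\Omega\smallsetminus T)$.
\end{proof}

\subsection{Tilting modules}

We use standard notation for partitions and symmetric functions. The sum $\mu+\nu$ is taken row by row, and $\pi_g$ is the power sum function associated with the cycle type of $g$. The simple module labelled by a $p$-regular partition $\la$ is $D^\la$. The composition factors of the $\SSS_n$-module $(\F^k)^{\otimes n}$ are the $D^\la$ with at most $k$ rows.

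Let $\Delta(\la)$ and $T(\la)$ be the Weyl module and the indecomposable tilting module of highest weight $\la$ for $\GL_k(\F)$. The following facts can be found in \cite{Do}, \cite{Er} and \cite[Chapter II.E]{Ja}.

Tilting modules are closed under tensor products, duals and summands, and have no higher extensions between them. Each Weyl module has a finite coresolution by tilting modules. For each partition $\nu$ there is a symmetric function $t_\nu$ whose specialization to $k$ variables is the character of $T(\nu)$ if $\nu$ has at most $k$ rows, and is zero otherwise. We have $t_{(1^i)}=e_i$, and $t_\nu=s_\nu$ if $|\nu|<p$. The $t_\nu$ form a basis of the ring of symmetric functions.

Write $\phi_\la(f)$ for the coefficient of $t_\la$ in $f$. If $\la$ has at most $k$ rows, it can be computed in $k$ variables. The number $\phi_\la(t_\mu t_\nu)$ is nonnegative, equals $1$ if $\la=\mu+\nu$, and is zero unless $\la\unlhd\mu+\nu$.

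For $p$-regular $\nu$, the function $t_\nu$ is the Frobenius characteristic of the ordinary character of the projective cover of $D^\nu$. Consequently, for $p$-regular $\la,\mu,\nu$, the Brauer character of $D^\la$ is $g\mapsto\phi_\la(\pi_g)$, and
\begin{equation}\label{branch}
[D^\la|_{\SSS_{|\mu|}\times\SSS_{|\nu|}}:D^\mu\boxtimes D^\nu]=\phi_\la(t_\mu t_\nu).
\end{equation}
Also $e_1^N=\sum_\nu(\dim D^\nu)t_\nu$, summed over the $p$-regular partitions of $N$.

\begin{lem}\label{cols}
Let $\la$ be $p$-regular, let $\beta$ be any partition, and let $f$ be a product of functions $t_\nu$. Then $\phi_\la(e_1^{|\beta|}f)\ge\phi_\la(t_\beta f)$. In particular, if $\la=\beta+\mu$ with $\mu$ $p$-regular, then $D^\la$ involves $D^\mu$.
\end{lem}

\begin{proof}
Let $V=\F^k$ with $k\ge|\la|$. The module $T(\la)$ is a summand of $V^{\otimes|\la|}$, so it is projective among polynomial modules. The module $T(\beta)$ is a summand of a product of exterior powers of $V$, so it is a quotient of $V^{\otimes|\beta|}$. If $M$ is the tilting module with character $f$, then the summands $T(\la)$ of $T(\beta)\otimes M$ therefore lift to $V^{\otimes|\beta|}\otimes M$. For the last assertion, take $f=t_\mu$ and use \eqref{branch}.
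\end{proof}

The next result is the main ingredient of the proof. Note that the bound is independent of both $\la$ and $p$.

\begin{prop}\label{key}
Let $P=T(\la)$, and let $Y$ be any Weyl module for $\GL_k(\F)$. When the character of $Y\otimes P$ is expanded in characters of indecomposable tilting modules, the coefficient of the character of $P$ has absolute value at most $\dim Y$.
\end{prop}

\begin{proof}
Call a morphism $f$ of tilting modules {\it null} if there is no tilting module $Z$ such that $1_P$ factors through $1_Z\otimes f$. Since $\End(P)$ is local, the null morphisms form a tensor ideal. Let $\mathcal C$ be the quotient of the category of tilting modules by this ideal. It is a symmetric monoidal Krull--Schmidt category. The indecomposable modules which remain nonzero in $\mathcal C$ remain indecomposable and pairwise non-isomorphic. As $P$ is a summand of $P\otimes P^*\otimes P$, all tensor powers of $P$ are nonzero in $\mathcal C$. Let $a_j=\sum_{\sigma\in\SSS_j}\mathrm{sgn}(\sigma)\sigma$, acting on $j$th tensor powers.

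(i) We claim that for each morphism $f:A\to B$ there is a morphism $h$ such that
\begin{equation}\label{regular}
1_P\otimes f=(1_P\otimes f)\,h\,(1_P\otimes f)\quad\text{in }\mathcal C.
\end{equation}
Put $d_j=a_jf^{\otimes j}$. Then $d_0$ is not null, while $d_j=0$ for $j>\dim B$. Choose $j$ such that $d_{j+1}$ is null and $d_j$ is not. From $a_{j+1}=(a_j\otimes1)\bigl(1-\sum_{i\le j}(i,j+1)\bigr)$ we obtain
$$d_j\otimes f=\sum_{i\le j}(a_j\otimes1)\,(i,j+1)\,f^{\otimes(j+1)}\quad\text{in }\mathcal C.$$
Write $f_u$ for $f$ applied in position $u$. Then $f^{\otimes(j+1)}=f_i\,f'f_{j+1}$, where $f'$ applies $f$ in the other positions. Moreover $(i,j+1)f_i=f_{j+1}(i,j+1)$, and $a_j\otimes1$ commutes with $f_{j+1}$. Hence
$$d_j\otimes f=(1\otimes f)\,h'\,(1\otimes f)$$
in $\mathcal C$, for some $h':A^{\otimes j}\otimes B\to B^{\otimes j}\otimes A$. Since $d_j$ is not null, we can write $1_P=\beta(1_Z\otimes d_j)\alpha$. Now \eqref{regular} holds with $h=(\beta\otimes1_A)(1_Z\otimes h')(\alpha\otimes1_B)$.

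(ii) Let $X$ be a finite tilting coresolution of $Y$. By (i), each differential of $X\otimes P$ is, in $\mathcal C$, a projection onto a summand followed by the inclusion of a summand. So in $\mathcal C$ this complex is the direct sum of a contractible complex and a complex $H$ with zero differential. Let $c$ be the number of summands $P$ of $H$, counted over all degrees. The coefficient in the statement is the alternating sum of the multiplicities of $P$ in the terms of $X\otimes P$. The contractible part contributes nothing, so its absolute value is at most $c$.

(iii) For $u\ge1$ let $X_u=X^{\otimes u}\otimes P$. By induction, $X_u$ has in $\mathcal C$ a direct summand $Q$ with zero differential which consists of $m=c^u$ shifted copies $P_1,\dots,P_m$ of $P$. Suppose that $m>(\dim Y)^u\dim P$. Let $\SSS_m$ act on $X_u^{\otimes m}$ with the usual sign rule. This complex is a coresolution of $(Y^{\otimes u}\otimes P)^{\otimes m}$, on which $a_m$ is zero. Since tilting modules have no higher extensions between them, $a_m$ is null-homotopic on $X_u^{\otimes m}$.

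It is then null-homotopic in $\mathcal C$ on the summand $Q^{\otimes m}$, and hence zero there. But its component from $P_1\otimes\cdots\otimes P_m$ to itself is the identity of $P^{\otimes m}$, a contradiction. Thus $c^u\le(\dim Y)^u\dim P$ for all $u$, and so $c\le\dim Y$.
\end{proof}

\subsection{Some character estimates}

Call a module $U$ {\it $m$-spread on} $\SSS_N$ if some complex linear combination $\psi$ of the Brauer characters of the composition factors of $U|_{\SSS_N}$ satisfies
$$\psi(1)=1\quad\text{and}\quad|\psi(g)|\le m^{-\supp(g)}\ \text{ for all $p$-regular }g\in\SSS_N.$$
This property passes to smaller $N$. The tensor product of an $m$-spread module and an $m'$-spread module is $mm'$-spread. Part (ii) below uses a maximization argument familiar from the study of spread set systems \cite{ALWZ}.

\begin{lem}\label{spread}
Let $U$ be an $\F\SSS_N$-module.
\begin{enumerate}[\rm(i)]
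\item If $U$ is $2N$-spread on $\SSS_N$, then $U$ covers $\SSS_N$.
\item Let $k>1$ and $0<\gamma<1/8$. Suppose that a linear combination $\eta$ of the Brauer characters of the composition factors of $U$ satisfies $\eta(1)\ge k^{(1-\gamma)N}$, and $|\eta(g)|\le k^{\gamma N+\cyc(g)}$ for all $p$-regular $g$. Then $U$ is $k^{1/4}$-spread on $\SSS_{N'}$, where $N'=\lceil(1-8\gamma)N\rceil$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At most $N^s$ permutations move exactly $s$ points, so $\sum_{g\ne1}|\psi(g)|<1$. Hence $\psi$ has nonzero inner product with the character of each indecomposable projective module. These inner products are the coefficients of the irreducible Brauer characters in $\psi$.

(ii) Choose a $p$-regular $g_0$ maximizing $|\eta(g_0)|k^{\supp(g_0)/4}$. Comparing with the identity and using $\cyc(g_0)\le N-\supp(g_0)/2$, we get $\supp(g_0)\le8\gamma N$. On the symmetric group of the fixed points of $g_0$, the function $\psi(g)=\eta(g_0g)/\eta(g_0)$ satisfies the required inequality by maximality. It lies in the required span, because the irreducible Brauer characters of a direct product are products of those of the factors.
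\end{proof}

\begin{lem}\label{ladder}
Suppose that $N$ nodes of a $p$-regular partition $\la$ lie in the first $L$ rows and the first $L$ columns. Then $\dim D^\la\ge(N/epL)^N$. For an arbitrary partition $\la$ with this property, $\chi^\la(1)\ge(N/2eL)^N$.
\end{lem}

\begin{proof}
Let $a_j$ be the number of nodes $(u,v)$ of $\la$ on the ladder $u+(p-1)(v-1)=j$. Starting from the trivial group, apply $(1-j)$-induction $a_j$ times, for $j=1,2,\dots$ in turn. The result is a summand of the regular module. Its ordinary character is $\prod_ja_j!$ times $\chi^\la$, plus characters labelled by lexicographically smaller partitions; see \cite[\S6.3]{JK} and \cite[\S6]{LLT}. So it contains the projective cover of $D^\la$ with multiplicity $\prod_ja_j!$, and $\dim D^\la\ge\prod_ja_j!$. The given nodes lie on at most $pL$ ladders, so this product is at least $N!/(pL)^N$.

For the ordinary degree, count in the same way the standard tableaux obtained by filling the antidiagonals one after another.
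\end{proof}

If $\mu$ has at most $k$ rows, then $\chi^\mu(g)$ is the integral of $\pi_g\overline{s_\mu}$ over the unitary group $\mathrm U(k)$. Hence
\begin{equation}\label{ordinary}
|\chi^\mu(g)|\le k^{\cyc(g)}.
\end{equation}

\begin{prop}\label{rect}
Let $\la=(s^k)+\la^-$ be a $p$-regular partition with exactly $k$ rows, and let $N=sk$. Assume that $s\ge k^3$ and $k\ge p_0^{50}$, where either $p_0=p$, or $p_0=2$ and $p>|\la|$. Let $H$ be the direct sum of the simple $\F\SSS_N$-modules $D$ such that $D^\la$ involves $D\boxtimes D^{\la^-}$. Then $H$ is $k^{1/4}$-spread on $\SSS_{\lceil N/2\rceil}$.
\end{prop}

\begin{proof}
By \eqref{branch}, the function $\eta(g)=\phi_\la(\pi_gt_{\la^-})$ is a linear combination of the Brauer characters of the summands of $H$. We work with $\GL_k$, where $T(\la)=T(\la^-)\otimes\det^s$. Proposition \ref{key}, applied to $Y=\Delta(\mu)\otimes\det^{-s}$, gives $|\phi_\la(s_\mu t_{\la^-})|\le\dim\Delta(\mu)$ for $\mu\vdash N$. There are at most $(N+1)^{k^2}$ semistandard tableaux of size $N$ with entries at most $k$. So by \eqref{ordinary}, and since $N\ge k^4$,
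$$|\eta(g)|\le(N+1)^{k^2}k^{\cyc(g)}\le k^{N/16+\cyc(g)}.$$

Next we bound $\eta(1)$. Let $\kappa$ be obtained from $\la$ by keeping one column of each length. Then $\kappa$ is $p$-regular, has $k$ rows, and $\kappa_1\le k$. There is a split injection $T(\la)\to T(\kappa)\otimes T(\la-\kappa)$. By adjunction it factors through $T(\kappa)\otimes T(\kappa)^*\otimes T(\la)$. So $T(\la)$ is a summand of
$$T(\kappa)\otimes T(\kappa)^*\otimes T(\la)\cong T(\kappa^+)\otimes T(\beta)\otimes T(\la^-),$$
where $\kappa^+=\kappa+((s-k)^k)$ is $p$-regular and $\beta=(k-\kappa_k,\dots,k-\kappa_1)$. Lemmas \ref{cols} and \ref{ladder} now give
$$\eta(1)=\phi_\la(e_1^Nt_{\la^-})\ge\dim D^{\kappa^+}\ge(k/ep_0)^{N-k^2}\ge k^{15N/16}.$$
Apply Lemma \ref{spread}(ii) with $\gamma=1/16$.
\end{proof}

We also need bounds for two families of individual Brauer characters. Let $\delta=(k-1,\dots,1,0)$ and $q=p^f$, and let $\mathrm{St}_q=T((q-1)\delta)$ be the Steinberg module for $\GL_k$. We use the following facts from \cite[II.10.5, E.8, E.9]{Ja}. The functor $M\mapsto\mathrm{St}_q\otimes M^{[f]}$, where $[f]$ denotes the Frobenius twist, is an equivalence onto a sum of blocks. It takes $\Delta(\nu)$ and $T(\nu)$ to $\Delta((q-1)\delta+q\nu)$ and $T((q-1)\delta+q\nu)$. If $T(\la)$ is a summand of some $\mathrm{St}_q\otimes M$, then it is projective over the $f$th Frobenius kernel, and hence $\la-(q-1)\delta$ is dominant.

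\begin{prop}\label{tame}
Let $k$ be large, and let $\la\vdash n$ have at most $k$ rows, where $n\ge k^4$. Suppose that either $p>2k^2$, or $\la=(q-1)\delta+q\nu$ for a partition $\nu$ and a power $q\ge k$ of $p$. Then $|\phi_\la(\pi_g)|\le4^nk^{\cyc(g)}$ for all $g\in\SSS_n$.
\end{prop}

\begin{proof}
We work in $k$ variables. The norm $\|f\|=\sum_\nu|\phi_\nu(f)|\dim T(\nu)$ is submultiplicative. Put $M=k^2$ and $R=(2M+2)^k$. There are at most $(n+1)^k$ partitions $\mu\vdash n$ with at most $k$ rows, so by \eqref{ordinary} it suffices to prove that
$$|\phi_\la(s_\mu)|\le k!\,R^k2^n.$$

(i) Let $p>2k^2$. Schur functions of degree less than $p$ are tilting characters. So $\|h_i\|\le R$ for $i\le M$, and $\sum_{u<k}\|s_{(M,1^u)}\|\le R$. The identity
$$h_{M+i}=\sum_{u=0}^{k-1}(-1)^us_{(M,1^u)}h_{i-u}$$
gives $\|h_i\|\le R^{1+i/M}\le2^iR$ by induction. The Jacobi--Trudi formula yields $\|s_\mu\|\le k!\,R^k2^n$.

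(ii) Let $\la=(q-1)\delta+q\nu$. By the facts just quoted, $\phi_\la(s_\mu)=0$ unless $\mu=(q-1)\delta+q\rho$ for a partition $\rho$, in which case $\phi_\la(s_\mu)=\phi_\nu(s_\rho)$. Now $h_i$ is a signed sum of at most $2^i$ products of elementary symmetric functions, so $\|h_i\|\le(2k)^i$. Therefore $|\phi_\nu(s_\rho)|\le\|s_\rho\|\le k!\,(2k)^{n/q}\le k!\,2^n$.
\end{proof}

\section{Young subgroups}\label{young}

For $m\le n$, let $L_n(m)$ denote the Young subgroup $(\SSS_m)^{\lfloor n/m\rfloor}$ of $\SSS_n$. If $m\le q\le n$, then $L_n(m)$ contains a conjugate of $L_q(m)^{\lfloor n/q\rfloor}$. So (R1) and (R2) show that
\begin{equation}\label{subst}
(L_q(m_i))_i\to\SSS_q\quad\text{implies}\quad(L_n(m_i))_i\to L_n(q).
\end{equation}

\subsection{Orbits of polynomial size}

\begin{prop}\label{glue}
There are absolute constants $\epsilon>0$ and $s$ such that $L_n(r)^{[s]}\to\SSS_n$ for all large $n$, where $r=\lfloor n^{1-\epsilon}\rfloor$.
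\end{prop}

\begin{proof}
Let $B$ be a large absolute integer constant, and put $\epsilon=B^{-3}$ and $a=\lfloor n/r\rfloor$. The symbol $\theta$ denotes quantities which are $O(1/B)$ once $n$ is large, with implied constant independent of $B$. Set $b=a^B$ if $p>2a^{2B+2}$, and $b=a^{B^2}$ otherwise. Let $k=ab$. Then
$$n^\epsilon\le k\le n^{2/B},\qquad b=k^{1-\theta},\qquad\text{and either }\ p>2k^2\ \text{ or }\ p\le k^{3/B}.$$
By Lemma \ref{easy}(ii), choose a $p$-core size $r'$ with $r-3\sqrt r\le r'\le r-\sqrt r$. Put $n'=ar'=n-o(n)$. Let $\mu\vdash r'$ have $b$ distinct parts, with $\mu_1-\mu_b\le b$, and let $E=(D^\mu)^{\boxtimes a}$.

By Lemma \ref{easy}(iii), there are two simple $L_n(r)$-modules with the following property. If $U$ is a product of two $\SSS_n$-modules involving them, then the projective cover of $E$ is a summand of the restriction of $U$ to $(\SSS_{r'})^a$. We shall show that a product of boundedly many such modules $U$ is $n^{\epsilon/4}$-spread on some $\SSS_N$ with $N=(1-\theta)n$. For $B$ large, Lemmas \ref{spread}(i) and \ref{easy} then show that a bounded product is full on some $\SSS_N$ with $N\ge0.98n$, and Lemma \ref{boost} completes the proof.

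(i) Write $V=\F^k=V_1\oplus\cdots\oplus V_a$ with $\dim V_u=b$. The module $\boxtimes_uV_u^{\otimes r'}$ involves $E$, so there is an $(\SSS_{r'})^a$-homomorphism from $U$ to it whose image involves $E$. Its induction to $\SSS_{n'}$ is a summand of $V^{\otimes n'}$. By Frobenius reciprocity, $U|_{\SSS_{n'}}$ has a quotient $W\subseteq V^{\otimes n'}$ which involves $E$. Let $D^\la$ be a composition factor of $W$ involving $E$. Then $\la$ has at most $k$ rows, and $\la_1\le a\mu_1\le2n/b$ by \eqref{branch}.

(ii) Suppose that $p>2k^2$. The partition $\mu$ is a sum of copies of $(b^b)$ and a partition of size at most $2b^2$. As $b^2<p$, we get $\dim D^\mu\ge(b/2e)^{r'-2b^2}$ from \eqref{branch} and Lemma \ref{ladder}. Hence $\dim D^\la\ge\dim E\ge k^{(1-\theta)n}$. By Proposition \ref{tame} and Lemma \ref{spread}(ii), the module $U$ itself is $k^{1/4}$-spread on $(1-\theta)n$ points, as required.

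(iii) From now on let $p\le k^{3/B}$. Let $q$ be the least power of $p$ with $q\ge k$, and put $j=|(q-1)\delta|\le k^4$. Note that $n'+j\le n$. Let $M$ be the permutation module of $\SSS_n$ on $j$-tuples of distinct points.

Let $\widetilde W$ be the $\SSS_{n'+j}$-submodule of $V^{\otimes(n'+j)}$ generated by $W\otimes V^{\otimes j}$. It is a quotient of a sum of copies of $\Ind_{\SSS_{n'}}^{\SSS_{n'+j}}U$, so $U\otimes M$ involves all its composition factors. One of these factors, say $D^{\la^+}$, involves $D^\la\boxtimes D^{(q-1)\delta}$. The partition $\la^+$ has at most $k$ rows, because $\widetilde W$ lies in a tensor power of $V$. By \eqref{branch}, the $\GL_k$-module $T(\la^+)$ is a summand of $T(\la)\otimes\mathrm{St}_q$. Thus $\la^+-(q-1)\delta$ is a partition, and we can write
$$\la^+=\la^*+\beta,\qquad\la^*=(q-1)\delta+q\nu,\qquad|\beta|\le qk^2.$$
By Lemma \ref{cols}, $U\otimes M$ involves $D^{\la^*}$. We have $|\la^*|=n-o(n)$ and $\la^*_1\le\la_1+qk\le3n/b$. So $\dim D^{\la^*}\ge k^{(1-\theta)n}$ by Lemma \ref{ladder}. As in (ii), it follows that $U\otimes M$ is $k^{1/4}$-spread on $(1-\theta)n$ points.

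(iv) It remains to remove the factor $M$. Let $X$ be a product of $c=\lceil8/\epsilon\rceil$ modules $U$ as above. By (iii) and Lemma \ref{spread}(i), $X\otimes M^{\otimes c}$ covers some $\SSS_N$ with $N=(1-\theta)n$. We may take $N$ to be the size of a $p$-core $\kappa$. The restriction of $X\otimes M^{\otimes c}$ to $\SSS_N$ is a sum of modules $\Ind_{\SSS_{N-i}}^{\SSS_N}X$ with $i\le cj$. Since $D^\kappa$ is projective, $\Hom_{\SSS_{N-i}}(D^\kappa,X)\ne0$ for some such $i$. Hence $X|_{\SSS_{N-i}}$ has an indecomposable summand $Z$ in the block of a partition obtained by removing $i$ nodes from $\kappa$. Let $w$ be the weight of this block.

A $p$-core of size at most $n$ has at most $\sqrt{2pn}$ rows and columns. Removing a node from a partition moves one bead of its abacus display to an adjacent runner, and so changes the size of the core by $O(\sqrt{pn})$. Therefore
$$pw=O(cj\sqrt{pn})\le n^{1/2+\theta}.$$
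It follows that every partition in the block has at most $n^{1/2+\theta}$ rows and columns.

A defect group of the block moves $pw$ points \cite[6.2.45]{JK}. So a vertex $Q$ of $Z$ fixes a set of $N_1=N-i-pw$ points. The restriction of $Z$ to $Q\times\SSS_{N_1}$ has an indecomposable summand with vertex $Q$, and this is projective over $\SSS_{N_1}$. Thus $Z|_{\SSS_{N_1}}$ has a nonzero projective summand $R$. Let $\chi^\rho$ be a constituent of the ordinary character of $R$. On $p$-regular elements, $\chi^\rho$ is a sum of Brauer characters of composition factors of $X|_{\SSS_{N_1}}$.

Being projective, $R$ is also a summand of the restriction of the projective cover of $Z$. So $\rho$ is contained in a partition of the block, and Lemma \ref{ladder} gives $\chi^\rho(1)\ge n^{(1/2-\theta)N_1}$. On the other hand,
$$|\chi^\rho(g)|\le|\mathbf C_{\SSS_{N_1}}(g)|^{1/2}\le n^{\cyc(g)/2}.$$
By Lemma \ref{spread}(ii), with $\sqrt n$ in place of $k$, the module $X$ is $n^{1/8}$-spread on $(1-\theta)n$ points.
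\end{proof}

\begin{prop}\label{poly}
For each positive integer $A$ there is an integer $s(A)$ with the following property. Let $n\ge5$, and let $Y_1,\dots,Y_{s(A)}$ be Young subgroups of $\SSS_n$, each having at least $n/A$ points in orbits of size at least $\max(5,n^{1/A})$. Then $(Y_1,\dots,Y_{s(A)})\to\SSS_n$.
\end{prop}

\begin{proof}
By Lemma \ref{easy}(i) we may assume that $n$ is large in terms of $A$. Let $n_0=n$ and $n_{i+1}=\lfloor n_i^{1-\epsilon}\rfloor$, and let $r=n_u$ be the first term which is at most $n^{1/A}$. Then $r$ is large, and $u$ is bounded in terms of $A$.

Each $Y_i$ contains a conjugate of $(\SSS_r)^t$ with $t\ge n/2Ar$. Also $\SSS_r^{[s]}\to\SSS_r$, by Proposition \ref{glue} and (R1). By (R2), any $2As$ of the $Y_i$ therefore satisfy $(Y_i)_i\to L_n(r)$. Finally, $L_n(n_{i+1})^{[s]}\to L_n(n_i)$ for $i<u$, by Proposition \ref{glue} and \eqref{subst}. Now apply (R3) $u$ times.
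\end{proof}

\subsection{Orbits of arbitrary size}

\begin{lem}\label{lift}
There is an absolute constant $C_1$ with the following property. Let $p_0=p$ if $p\le n$, and $p_0=2$ otherwise. If $p_0^{200}\le m_i\le n$ for all $i$, and $\prod_im_i\ge n^{C_1}$, then $(L_n(m_i))_i\to\SSS_n$.
\end{lem}

\begin{proof}
We may assume that $n$ is large. Let $m$ be one of the $m_i$. Choose $\mu\vdash m$ with distinct parts, all at most $2\sqrt m$, and let $W$ be an $\SSS_n$-module involving $(D^\mu)^{\boxtimes\lfloor n/m\rfloor}$. This module is involved in a composition factor $D^\la$ of the restriction of $W$ to $\SSS_{m\lfloor n/m\rfloor}$. Then $|\la|\ge n/2$, and $\la_1\le2n/\sqrt m$ by \eqref{branch}. If $p>n$, the same bound holds for the conjugate partition $\la'$. Put $r=\lfloor\sqrt n\rfloor$ and $t=\lfloor n/30r\rfloor$. There are two cases.

(a) {\it At least $n/8$ nodes of $\la$ lie in columns of length at most $n^{1/10}$, or $p>n$ and this holds for $\la'$.} We claim that there are $m^{1/12}$-spread $\SSS_r$-modules $H_1,\dots,H_t$ such that $W$ involves every composition factor of $H_1\boxtimes\cdots\boxtimes H_t$. The claim is unaffected by tensoring with the sign module, so we may assume that the condition holds for $\la$.

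The columns of length less than $m^{1/3}$ contain at most $2nm^{-1/6}<n/100$ nodes. For each $k$ with $m^{1/3}\le k\le n^{1/10}$, divide the columns of length $k$ into groups of $\lceil2r/k\rceil$ consecutive columns, leaving a remainder. Each group has between $2r$ and $3r$ nodes, and the remainders contain $o(n)$ nodes in all. So we can select $t$ groups.

Now strip off the columns of $\la$ from left to right. The partition that is left is always $p$-regular. When we reach a selected group, Proposition \ref{rect} applies. It gives a module $H$ which is $m^{1/12}$-spread on $\SSS_r$, and each summand of $H$ occurs together with the same simple module for the columns that are left. For the other columns use Lemma \ref{cols}. The claim follows by transitivity of restriction.

(b) {\it Otherwise,} at least $n/4$ nodes of $\la$ lie in the first $n^{9/10}$ rows and the first $n^{9/10}$ columns. (If $p\le n$, we use the fact that $\la$ has at most $\sqrt{2pn}\le n^{9/10}$ rows.) Since $p_0\le n^{1/200}$, Lemma \ref{ladder} gives $\dim D^\la\ge n^{n/50}$. By Lemma \ref{laty}, $W$ is full on a Young subgroup of order at least $n^{n/200}$. This subgroup has at least $n/400$ points in orbits of size at least $n^{1/400}$.

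Now take such a module $W_i$ for each $m_i$. If at least $s(400)$ of them are of type (b), then their product is full by Proposition \ref{poly}. If not, and $C_1$ is large enough, the modules of type (a) contain $s(400)$ disjoint families, each with $\prod m_i\ge n^{12}$. By Lemma \ref{spread}(i), applied to each of the $t$ factors, the product of each family covers $(\SSS_r)^t$. Proposition \ref{poly} again completes the proof.
\end{proof}

\begin{thm}\label{layers}
There is an absolute constant $C_2$ such that, if $5\le m_i\le n$ for all $i$ and $\prod_im_i\ge n^{C_2}$, then $(L_n(m_i))_i\to\SSS_n$.
\end{thm}

\begin{proof}
By Lemma \ref{easy}(i) we may assume that $n\ge2^{200}$. By \eqref{subst} and (R3), we may replace a batch of entries $m_i$ by a single entry $q\le n$, provided that the batch satisfies $(L_q(m_i))_i\to\SSS_q$. We do this in three rounds. In each round we form as many batches as possible from the specified entries, and discard the rest of those entries.

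(i) Take $q=2^{200}$, and form batches of $q!$ entries less than $q$, using Lemma \ref{easy}(i). If $p>n$, we stop here.

(ii) Take $q=p-1$, and form batches of entries less than $q$ with product between $q^{C_1}$ and $q^{C_1+1}$. Here we use Lemma \ref{lift} for $\SSS_q$, where $p_0=2$.

(iii) Take $q=\min(n,p^{200})$. All entries are now at least $q^{1/400}$. Form batches of $s(400)$ entries less than $q$, using Proposition \ref{poly}.

In each round, every batch has product at most $q^c$ for an absolute constant $c$, and so does the discarded set. Hence the product of the final list exceeds any prescribed power of $n$, provided that $C_2$ is large enough. Either the final list satisfies the hypothesis of Lemma \ref{lift}, or all its entries equal $n$ and Proposition \ref{poly} applies.
\end{proof}

\section{Symmetric groups: Proof of Theorem \ref{main1}}\label{sym}

Fix $z\in\{3,5\}$ with $z\ne p$. Let $n\ge5$, and let $V$ be a simple $\F\SSS_n$-module with $\dim V>1$. Define the {\it rank} of $V$ to be the largest $l$ for which there are disjoint $z$-cycles $\sigma_1,\dots,\sigma_l$ with $\prod_i(\sigma_i-1)V\ne0$. This is a variant of the ranks introduced in \cite{KLT}. Clearly $1\le l\le n/3$.

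\begin{lem}\label{rank}
Let $V$ have rank $l$.
\begin{enumerate}[\rm(i)]
\item Let $5\le K\le n$, and choose at most $l$ of the factors of $L_n(K)$. Then $V$ involves a simple $L_n(K)$-module whose components at the chosen factors have dimension greater than $1$.
\item If $l\le n/25$, then $V$ is $(1,\lfloor n/5\rfloor)$-local.
\item $V$ is full on a Young subgroup $Y$, all of whose nontrivial orbits have size at least $5$, such that
$$\log\dim V\le c\bigl(l\log(n/l)+y\bigr),\qquad y:=\max(0,\log|Y|-n^{2/3}),$$
where $c$ is an absolute constant.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Place one cycle $\sigma_i$ in each chosen factor. These cycles have order prime to $p$, so they have a common eigenvector, with all eigenvalues different from $1$, in some composition factor. As they are even, the corresponding components are not one-dimensional.

For the other parts, let $T$ be the set of points moved by the $\sigma_i$, and let $0\ne v\in\prod_i(\sigma_i-1)V$. By maximality, $v$ is fixed by every $z$-cycle outside $T$. So it is fixed by $\Alt(\Omega\smallsetminus T)$ if $n-|T|\ge5$.

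(ii) Choose $T_0\subseteq T$ minimal such that $\Alt(\Omega\smallsetminus T_0)$ fixes $v$. Then $T_0\ne\emptyset$, since $\dim V>1$. By minimality, a $3$-cycle moving one point of $T_0$ and two points outside $T_0$ does not fix $v$.

(iii) As $v$ generates $V$, we have $\dim V\le24\binom n{|T|}\dim(\F\Sym(T)v)$. Apply Lemma \ref{laty} to $\Sym(T)$, and discard the orbits of size at most $4$. This gives a subgroup $Y\le\Sym(T)$ with
$$\log\dim V=O\bigl(l\log(n/l)+\log|Y|\bigr).$$
If $l\le n^{9/10}$, then $\log|Y|\le5l\log n\le50\,l\log(n/l)$. Otherwise $n^{2/3}\le l\log(n/l)$. In both cases the stated inequality follows.
\end{proof}

\begin{prop}\label{linear}
There is an absolute integer constant $C_3$ such that, for $n\ge5$, every tensor product of $C_3n$ simple $\F\SSS_n$-modules of dimension greater than $1$ is full.
\end{prop}

\begin{proof}
We may assume that $n$ is large. Suppose that $8n$ of the modules have rank at most $n/25$. By Lemmas \ref{rank}(ii) and \ref{local}, any eight of them give a coefficient which is nonzero at $1$ and is supported on the stabilizer of a prescribed point. So their product is full.

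Otherwise, all but $8n$ of the modules have rank greater than $n/25$. By Lemma \ref{rank}(i), any $600$ of these involve simple $L_n(5)$-modules such that each factor $\SSS_5$ receives at least $120$ components of dimension greater than $1$. By Lemma \ref{easy}(i), their product is full on $L_n(5)$. By Theorem \ref{layers}, $O(\log n)$ such batches suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} for $\SSS_n$]
(i) For any finite group $G$, the product of two full modules $X,X'$ has $\F G$ as a summand. Indeed, let $P(D)$ denote the projective cover of a simple module $D$. Its multiplicity as a summand of $P(E)\otimes X'$ is $[X'^*\otimes D:E]$. The sum of these numbers over all simple $E$ is the length of $X'^*\otimes D$. This is at least $\dim D$, since no simple module has dimension greater than $\dim X'$.

Each $V_i$ has dimension at most $|G|^{1/2}$, so after increasing $C$ we can divide the $V_i$ into any bounded number of families, each satisfying the hypothesis. It therefore suffices to prove that $\bigotimes_iV_i$ is full. We may assume that $n$ is large and that $\dim V_i>1$ for all $i$. Let $l_i,Y_i,y_i$ be as in Lemma \ref{rank}. Then one of the sums $\sum_iy_i$ and $\sum_il_i\log(n/l_i)$ is at least $C'n\log n$, where $C'$ is as large as we wish.

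(ii) Suppose that $\sum_iy_i\ge C'n\log n$. Let $r=\lfloor\sqrt n\rfloor$ and $t=\lfloor n/r\rfloor$. Cut each orbit of $Y_i$ of size $m'\ge5$ into pieces of size $m$, where $m$ is the largest number $5\cdot2^u$ not exceeding $\min(m',r)$. The pieces cover at least half of the orbit, and $\log m\ge\frac13\log m'$. For each $m$, collect the pieces of size $m$ into bundles of $\lfloor r/m\rfloor$. This leaves at most $r\log_2n$ points of the pieces unused.

A bundle is a copy of $L_r(m)$; give it weight $\log m$. It moves between $r/2$ and $r$ points, so there are at most $3t$ bundles. Keep the $t$ heaviest, or all of them if there are fewer. Their total weight is at least $y_i/18r$.

For each $i$ in turn, assign the bundles of $Y_i$ to distinct factors of $L_n(r)=(\SSS_r)^t$, with heavier bundles going to factors of smaller current load. The loads of two factors then never differ by more than $\log r$. If $C'$ is large, every final load is at least $C_2\log r$. By Theorem \ref{layers} and (R2), the product of the $V_i$ is full on $L_n(r)$.

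Since $y_i\le n\log n$, a larger value of $C'$ gives $s(3)$ disjoint families of modules with this property. By Proposition \ref{poly}, the whole product is full.

(iii) Suppose that $\sum_il_i\log(n/l_i)\ge C'n\log n$. Replace $l_i$ by $\min(l_i,\lfloor n/5\rfloor)$, which loses a factor of at most $2$ in this sum. Let $K_u=5^{2^u}$ for $u\ge0$, and put $V_i$ in class $u$ if $K_u\le n/l_i<K_u^2$. In each class, form as many batches as possible with $C_3n\le\sum l_i<(C_3+1)n$.

Consider a batch in class $u$. For each $V_i$ in it, choose $l_i$ factors of $L_n(K_u)$, running through the factors cyclically. Each factor is chosen at least $C_3K_u$ times. By Lemma \ref{rank}(i) and Proposition \ref{linear}, the product of the batch is full on $L_n(K_u)$.

Since $\sum_{K_u\le n}\log K_u\le2\log n$, the sum of $\log K_u$ over all batches is at least
$$\frac{\sum_il_i\log(n/l_i)}{2(C_3+1)n}-2\log n.$$
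This exceeds $C_2\log n$ if $C'$ is large. By Theorem \ref{layers}, the whole product is full.
\end{proof}

\section{Alternating groups: Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}\label{alt}

A simple module of dimension greater than $1$ for $\SSS_n$ or $\AAA_n$, where $n\ge5$, is faithful for the group. On it, the elementary abelian group generated by $\lfloor n/5\rfloor$ disjoint $z$-cycles is diagonalizable. Hence its dimension is at least
\begin{equation}\label{mindim}
\max(2,\lfloor n/5\rfloor)\ge n^{1/4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1} for $\AAA_n$]
As before, we may assume that $n$ is large and that every $V_i$ is nontrivial, and it suffices to prove that the product is full. Let $H\cong\SSS_{n-2}$ be the stabilizer in $\AAA_n$ of $\{n-1,n\}$. Since $H$ has index less than $n^2$, some composition factor of $V_i|_H$ has dimension at least $n^{-2}\dim V_i$. Since $H$ is not solvable, some composition factor has dimension greater than $1$, hence at least $(n-2)^{1/4}$. So $V_i$ involves a simple $H$-module of dimension at least $(\dim V_i)^{1/20}$.

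If $C$ is large, the result for $\SSS_{n-2}$ gives $17$ disjoint families of the $V_i$, each with product full on $\AAA_{n-2}$. Apply Lemma \ref{local} with $l=1$ and $j=2$ to sixteen of these products. We obtain a coefficient which is nonzero at $1$ and is supported on the elements fixing $n-1$ and $n$. The last product has a coefficient whose restriction to $\AAA_{n-2}$ has support $\{1\}$. Hence the whole product is full.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $k\ge C\log|G|/\log\dim V$, then $V^{\otimes k}$ has a free summand by Theorem \ref{main1}. So does $V^{\otimes k}\otimes D$ for every simple module $D$. Thus there is a path of length $k$ from $D$ to every vertex, which proves the upper bound.

By Proposition \ref{poly}, some product of $s(1)$ simple $\F\SSS_n$-modules is full, and so has dimension at least $\sqrt{n!}$. By Clifford theory, $G$ therefore has a simple module of dimension at least $|G|^c$, for an absolute constant $c>0$. Its distance from the trivial module is at least $c\log|G|/\log\dim V$.
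\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By \eqref{mindim}, a product of at least $Cn$ such modules has dimension at least $|G|^{C/4}$. Now apply Theorem \ref{main1}.
\end{proof}

\end{document}
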